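# A uniform volume gap for differentiable rigidity under a lower Ricci bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f:Y\to X$ be a map of non-zero degree from a closed $n$-manifold with $\mathrm{Ric}\ge-(n-1)$ to a closed hyperbolic $n$-manifold. For $n\ge8$ we show that $f$ is homotopic to a smooth covering whenever $\mathrm{vol}(Y)\le|\deg f|\,\mathrm{vol}(X)+\varepsilon_n$, where $\varepsilon_n>0$ depends on the dimension only. This constant cannot be replaced by a quantity tending to infinity with the volume of $X$. The statement is false for $n=3$, where the optimal gap is linear in the systole. For $4\le n\le7$ a smaller power of the systole suffices.

## 1. Introduction

All closed manifolds are connected and oriented. Let $(X,g_0)$ be a closed hyperbolic manifold of dimension $n\ge3$, let $Y$ be a closed $n$-manifold, and let $f:Y\to X$ have non-zero degree. For a metric $g$ on $Y$ satisfying
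$$\mathrm{Ric}_g\ge-(n-1)g,\tag{1.1}$$
we define the *excess*
$$\mathcal E=\mathrm{vol}_g(Y)-|\deg f|\,\mathrm{vol}_{g_0}(X).$$
Besson, Courtois and Gallot [BCG] proved that $\mathcal E\ge0$, with equality only if $f$ is homotopic to a Riemannian covering. After the work of Bessières on the minimal volume [Be], the four authors obtained a gap.

**Theorem 1.1** ([BBCG]). *For $n\ge3$ and $d>0$ there is $\varepsilon(n,d)>0$ with the following property. If $\mathrm{diam}(X)\le d$, $\deg f=1$, $g$ satisfies (1.1) and $\mathcal E\le\varepsilon(n,d)\,\mathrm{vol}(X)$, then $f$ is homotopic to a diffeomorphism.*

There is now a version for RCD spaces [CDNPSW] and a related pinching theorem for the volume entropy [CRX], both with a diameter bound. Song [So] proved a stability theorem without curvature assumptions for a fixed $X$. Additive gaps for negatively curved targets were studied, in a different setting, by Connell [Co].

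Our main result is that in high dimensions the gap does not depend on $X$ or on the degree.

**Theorem 1.2.** *For every $n\ge8$ there is $\varepsilon_n>0$ with the following property. For all $X$, $Y$ and $f$ as above, $Y$ carries a metric satisfying (1.1) and*
$$\mathrm{vol}_g(Y)\le|\deg f|\,\mathrm{vol}_{g_0}(X)+\varepsilon_n$$
*if and only if $f$ is homotopic to a smooth covering.*

In the other dimensions we need only the length $\mathrm{sys}(X)$ of the shortest closed geodesic. Put $\sigma=\min(1,\mathrm{sys}(X))$.

**Theorem 1.3.** *For $3\le n\le7$ the same statement holds with $\varepsilon(n,\alpha)\,\sigma^\alpha$ in place of $\varepsilon_n$, where*
$$\alpha=1\ \ (n=3),\qquad\alpha>\tfrac12\ \ (n=4),\qquad\alpha>\tfrac13\ \ (n=5),\qquad\alpha>0\ \ (n=6,7).$$

A diameter bound controls both the systole and the volume, so these results contain Theorem 1.1. They apply, for instance, to all the exotic manifolds $X\sharp\Sigma$ of Farrell and Jones [FJ] at once.

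### 1.1 Sketch of the proof

We construct a natural map $F:Y\to X$ as in [BCG], but from harmonic measures. Its defect $\delta=1-\mathrm{Jac}\,F$ is non-negative and has integral $\mathcal E$. The excess also bounds the $L^1$ norm of the tension field of $F$ on the set where $F$ is uniformly Lipschitz. Over the thick part of $X$ one easily finds a region where $F$ is almost isometric.

The difficulty lies in the Margulis tubes, where unit balls may have volume much smaller than $\mathcal E$. We enter the tubes by induction on the distance to their cores. Around a point at depth about $R$, we compare the Laplacian inequality for the distance function with the hyperbolic isoperimetric inequality at radius $R$. The leading terms cancel, and the next terms have size $e^{(n-3)R}$. The errors have size about $\mathcal E\,e^{\lfloor(n+1)/2\rfloor R}$, which is negligible for $n\ge8$. In the limit we obtain a sharp Sobolev inequality for the harmonic measure on the sphere at infinity. It forces this measure to be visual, and $F$ to be almost isometric. A Ricci flow smoothing then produces the covering.

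Several ideas come from earlier work. X. Wang [Wa] used the sharp gradient estimate for harmonic functions to characterize hyperbolic space. The comparison of the Bishop–Gromov inequality with a conformal invariant at infinity comes from the rigidity of asymptotically hyperbolic manifolds [ST, DJ, LQS]. The test functions in Lemma 5.1 are Hersch's [He]. Counting estimates such as Lemma 2.1 go back to Reznikov [Re], and Jäckel [Ja] used one in a stability problem for Einstein metrics.

### 1.2 Optimality, low dimensions

**Proposition 1.4.** *(i) For every $n\ge3$ there are $k$-fold covers $X_k$ of a closed hyperbolic $n$-manifold, and metrics on $X_k\sharp(S^1\times S^{n-1})$ satisfying (1.1), whose excess over $X_k$ stays bounded as $k\to\infty$.*

*(ii) For $n=3$ there are degree one maps $Y_k\to X_k$, with $Y_k$ not hyperbolic and $\mathrm{sys}(X_k)\to0$, and metrics on $Y_k$ satisfying (1.1) with $\mathcal E\le2\,\mathrm{sys}(X_k)$.*

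*Proof.* (i) Take $X$ with positive first Betti number [Mi], and a smooth map $X\to\mathbf R/\mathbf Z$ which is onto on $\pi_1$. It lifts to $q:X_k\to\mathbf R/k\mathbf Z$ on the cyclic covers. Perform the connected sum in a fixed small ball inside $\{|q|<1\}$, with a metric independent of $k$. Choose $a>0$ so that this metric satisfies (1.1) after multiplication by $e^{2a}$.

Let $\phi$ be the function $(|q|-3)_+$ on the circle, mollified at scale $1$. Multiply the metric by $e^{2u}$, where $u=ae^{-\omega\phi}$ and $0<\omega<1$. On the hyperbolic part, the conformal change formula gives
$$\mathrm{Ric}+(n-1)e^{2u}g_0\ge\big(2(n-1)u-C\omega(u+u^2)\big)g_0.$$
This is non-negative for a small $\omega$ independent of $k$. The integral of $e^{nu}-1$ is bounded independently of $k$.

(ii) Let $X_k$ be distinct hyperbolic Dehn fillings of a one-cusped manifold $M$. By [NZ], $\mathrm{vol}(M)-\mathrm{vol}(X_k)\sim\frac\pi2\mathrm{sys}(X_k)$. Obtain $Y_k$ by replacing the solid torus $D^2\times S^1$ with $\Sigma\times S^1$, where $\Sigma$ is a one-holed torus. Then $Y_k$ maps to $X_k$ with degree one, and $\mathbf Z^2\subset\pi_1Y_k$.

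In the cusp of $M$, replace the warping function $e^{-t}$ by $e^{-t}+\omega\beta(t)e^t$, where $\beta$ is a fixed cut-off equal to $1$ for large $t$. Truncate at the minimum of this function. On $\Sigma\times S^1$, take the product of a hyperbolic metric with geodesic boundary of length $\sqrt\omega$ and a circle of length $\sqrt\omega$. Join the two totally geodesic tori by $dt^2+\omega g_t$, where $g_t$ is a slowly varying path of flat metrics, constant near its ends and independent of $\omega$.

After smoothing the warping functions, the curvature is at least $-1-o(1)$ and the volume is $\mathrm{vol}(M)+o(1)$ as $\omega\to0$. A slight rescaling gives (1.1). ∎

Thus the order of the gap is optimal for $n\ge8$ and for $n=3$. Part (i) also shows that the relative gap for arbitrary degree, announced in Theorem 1.6 of the arXiv version of [BBCG], has to depend on the degree. We do not know whether the systole can be removed for $4\le n\le7$. Our method needs $\lfloor(n+1)/2\rfloor<n-3$, and dimensions $6$ and $7$ are the case of equality.

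## 2. A priori estimates on $X$ and $(Y,g)$

The "if" part of the theorems follows by pulling back $g_0$. For the converse, we replace $X$ by a finite cover and choose orientations so that $f_*$ is onto $\Gamma=\pi_1X$ and $\deg f>0$. This preserves $\mathcal E$ and does not decrease $\sigma$. Let $\hat Y\to Y$ be the induced $\Gamma$-cover.

We write $\mathbf H$ for hyperbolic $n$-space, $\mathbb S=\partial\mathbf H$, and
$$N=n-1,\qquad j=\lfloor(n+1)/2\rfloor.$$
We prove both theorems together, assuming $\mathcal E\le\varepsilon\sigma^\alpha$ with $\alpha\in[0,1]$, where $\alpha=0$ if $n\ge8$. For $n\ge4$ our hypotheses allow us to fix $\vartheta\in(0,1)$ such that
$$j(1-\alpha)<\vartheta(N-2).\tag{2.1}$$
For $n=3$ we put $\vartheta=0$.

A point $x\in\mathbf H$ is *thin* if $d(x,\gamma x)<\mu$ for some $\gamma\in\Gamma\setminus\{1\}$, and *thick* otherwise. By the Margulis lemma we may fix $\mu=\mu(n)$ so that the following hold.

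- Distinct components of the thin part are more than $2$ apart.
- Each component contains the axis of its cyclic stabilizer, and the perpendicular from each of its points to this axis.
- The thick part is a deformation retract of the complement of these axes. It is therefore non-empty, and it is simply connected if $n\ge4$.

Let $t(x)$ be the distance from $x$ to the thick part. For thin $x$, let $s(x)$ be the distance to the axis of its component.

**Lemma 2.1.** *The number $m_L(x)$ of elements $\gamma\in\Gamma$ with $d(x,\gamma x)\le L$ is at most $C(n,L)\min(e^{jt(x)},1/\sigma)$. In particular,*
$$\mathcal E\,m_L(x)\le C(n,L)\,\varepsilon\,e^{j(1-\alpha)t(x)}.\tag{2.2}$$

*Proof.* Move $x$ to a fixed origin. The isometries displacing it by at most $L$ form a compact set, so it suffices to count the elements of $\Gamma$ in a fixed small neighbourhood of the identity. These lie in a cyclic group, which gives the bound $C/\sigma$.

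Their logarithms commute and are semisimple. They therefore span a space of dimension at most $j$, the rank of $\mathfrak{so}(n+1,\mathbf C)$. If there were more than $Ce^{jt(x)}$ of them, with $C$ large, two would differ by a Killing field of norm less than $\mu$ on $\bar B(x,t(x))$. Its exponential is a non-trivial element of $\Gamma$. This is impossible, because the ball contains a thick point. ∎

Let $V(R)$ be the volume of a hyperbolic $R$-ball. Besides the Bishop–Gromov inequality, we use two facts about a non-negative harmonic function $u$ on $\hat Y$:
$$|\nabla u|\le Nu,\tag{2.3}$$
$$u(y)\ge\frac1{V(R)}\int_{B(y,R)}u.\tag{2.4}$$
The first is the sharp form of Yau's estimate [LW, Lemma 2.1]. The second is the mean value inequality given by Laplacian comparison.

The isoperimetric profile of $\mathbf H$ is defined by $I(V(R))=V'(R)$. The ratio $I(w)/w$ is strictly decreasing. The function $I_0(w)=I(w)-Nw$ is positive, and for $N\ge3$,
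$$I_0(V(R))\sim\frac{2N^2}{N-2}\,e^{-2R}V(R)\qquad(R\to\infty).\tag{2.5}$$

**Lemma 2.2.** *Let $F:\hat Y\to\mathbf H$ be smooth. Let $\Omega$ be a bounded set of finite perimeter with unit normal $\mathbf n$, and let $w>0$ satisfy $w\ge\mathrm{vol}\,F(\Omega)$. Then*
$$\int_{\partial\Omega}|\mathrm{cof}(dF)\,\mathbf n|\ge\frac{I(w)}w\int_\Omega\mathrm{Jac}\,F.$$

*Proof.* The degree of $F|_\Omega$ is an integer-valued function $u$ of bounded variation. Its integral is $\int_\Omega\mathrm{Jac}\,F$, and its total variation is at most the left-hand side. Apply the isoperimetric inequality to the sets $\{|u|\ge l\}$, $l\ge1$, which have volume at most $w$, and sum. ∎

## 3. The natural map of a harmonic family

### 3.1 Construction

A family $(\nu_y)$ of probability measures on $\mathbb S$ is *harmonic* if $y\mapsto\nu_y(A)$ is harmonic for every Borel set $A$.

**Lemma 3.1.** *There is a $\Gamma$-equivariant harmonic family $(\nu_y)_{y\in\hat Y}$, and its measures have no atoms.*

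*Proof.* The measurable equivariant families form a non-empty, convex, weak-$*$ compact set. The heat semigroup acts on it by commuting continuous affine maps. The Markov–Kakutani theorem gives a fixed point, which is a harmonic family.

The mass of the largest atom of $\nu_y$ is $\Gamma$-invariant, and it is continuous by (2.3). Suppose that its maximum $m$ is positive. By the maximum principle, the set of $\xi$ with $\nu_y(\{\xi\})=m$ for all $y$ is non-empty. It is also finite and $\Gamma$-invariant, which is impossible for a lattice. ∎

Fix $y_*\in\hat Y$. By (2.3) and martingale convergence, $\nu_y=q(y,\cdot)\,\nu_{y_*}$ with $q(\cdot,\xi)$ positive and harmonic for almost every $\xi$. The vector field $p=-\frac1N\nabla\log q$ satisfies
$$|p|\le1,\qquad\mathrm{div}(qp)=0,\qquad\int p\,d\nu_y=0.$$

Let $B_\xi$ be a Busemann function and put $b=b(x,\xi)=\nabla B_\xi(x)$, so that $\nabla b=\mathrm{Id}-b\otimes b$. We define $F(y)$ as the barycenter of $\nu_y$, which is the unique solution of
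$$\int b(F(y),\xi)\,d\nu_y(\xi)=0\tag{3.1}$$
(see [BCG, Appendix A]). Barycenters converge when the measures converge weakly to a measure without atoms.

Put $H=\int b\otimes b\,d\nu_y$ and $\mathring H=H-\frac1n\mathrm{Id}$. Since $H<\mathrm{Id}$, the map $F$ is smooth, and differentiating (3.1) gives
$$(\mathrm{Id}-H)\,dF=NM,\qquad M=\int\langle p,\cdot\rangle\,b\,d\nu_y.\tag{3.2}$$
The map $F$ is equivariant, so it descends to a map homotopic to $f$. Hence the defect $\delta=1-\mathrm{Jac}\,F$ satisfies $\int_Y\delta=\mathcal E$.

### 3.2 Two technical lemmas

The first lemma is pointwise and does not use equivariance.

**Lemma 3.2.** *We have $|\mathrm{Jac}\,F|\le1$ and $|\mathring H|^2\le C\delta$. At a point where $|\mathring H|\le\frac15$, the spaces $T_y\hat Y$ and $T_{F(y)}\mathbf H$ can be identified by a direct isometry so that $dF=\mathrm{Id}+S$ and*
$$|S|^2+|\mathrm{tr}\,S|+\int\big(|b-p|^2+1-\langle b,p\rangle\big)\,d\nu_y\le C\delta.$$

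*Proof.* The Cauchy–Schwarz inequality and $|p|\le1$ give $|\det M|\le n^{-n/2}(\det H)^{1/2}$. The algebraic inequality of [BCG, Appendix B], valid for $n\ge3$ and $\mathrm{tr}\,H=1$, then gives
$$|\mathrm{Jac}\,F|\le\frac{N^n}{n^{n/2}}\,\frac{(\det H)^{1/2}}{\det(\mathrm{Id}-H)}\le1-c(n)|\mathring H|^2.$$

If $|\mathring H|\le\frac15$, then $dF$ is bounded by (3.2), so we may assume that $\delta$ is small. Since $\mathrm{tr}\,\mathring H=0$, equation (3.2) gives $\det(nM)=1+O(\delta)$. Use the polar decomposition to make $M$ symmetric and positive. Then
$$\int\langle b,p\rangle\,d\nu_y=\mathrm{tr}\,M\ge\det(nM)^{1/n}\ge1-C\delta.$$
As $|b-p|^2\le2(1-\langle b,p\rangle)$, this bounds the integral in the statement. It follows that $M=H+O(\sqrt\delta)$, and hence $S=O(\sqrt\delta)$. Finally, $\det(\mathrm{Id}+S)=1-\delta$ gives $\mathrm{tr}\,S=O(\delta)$. ∎

The tension field $\tau=\mathrm{tr}\,\nabla dF$ obeys an estimate which is linear in the excess.

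**Lemma 3.3.** *The integral of $|\tau|$ over $\{|\mathring H|\le\frac1{10}\}\subset Y$ is at most $C\mathcal E$.*

*Proof.* We work where $|\mathring H|\le\frac15$. The identification of Lemma 3.2 is used only for pointwise estimates and is never differentiated. Put $T=\int b\otimes b\otimes p\,d\nu_y$, so that $\int b\otimes b\otimes b\,d\nu_y=T+O(\sqrt\delta)$.

Take the Laplacian of (3.1). Since $b$ and $p$ have mean zero, we get
$$(\mathrm{Id}-H)\tau=-2\int\big(|dF^*b|^2+N\langle b,dF\,p\rangle\big)\,b\,d\nu_y=-2(N+2)\int\langle Sb,b\rangle\,b\,d\nu_y+O(\delta).$$
Thus $|\tau|\le C(\delta+|T|^2)$. Similarly, for a unit vector $u$,
$$\nabla_uH=-\int\big(2\langle b,dF\,u\rangle+N\langle p,u\rangle\big)\,b\otimes b\,d\nu_y=-(N+2)\,T(\cdot,\cdot,u)+O(\sqrt\delta).\tag{3.3}$$
Since $\mathrm{div}(qp)=0$ and $\nabla_pb=dF\,p-\langle b,dF\,p\rangle b$, the divergence of $T$ in its last slot is
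$$\int\nabla_p(b\otimes b)\,d\nu_y=O(\sqrt\delta).$$
The vector field $W=\langle\mathring H,T\rangle$ on $Y$ therefore satisfies
$$|W|\le C\sqrt\delta\,|T|,\qquad\mathrm{div}\,W\le-|T|^2+C\delta.$$

Let $\phi$ be a Lipschitz function of $|\mathring H|$, equal to $1$ below $\frac1{10}$ and to $0$ above $\frac15$. By (3.3), $|\nabla\phi|\le C$. Integrating $\mathrm{div}(\phi^2W)$ over $Y$ gives $\int\phi^2|T|^2\le C\mathcal E$. ∎

### 3.3 Good points

We shall consider sequences of data $(X,Y,g,f)$ and of points. We omit the index and extract subsequences freely. We write $\mathrm{vis}_x$ for the visual probability measure at $x\in\mathbf H$.

**Lemma 3.4.** *Suppose that $\mathrm{vol}\,B(y_0,L)\to V(L)$ for all $L$. Then $(\hat Y,y_0)$ converges to $\mathbf H$ in the pointed Gromov–Hausdorff topology, and the families $(\nu_y)$ subconverge weakly, locally uniformly in $y$, to a harmonic family on $\mathbf H$.*

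*Proof.* Under (1.1), balls of almost maximal volume are close to hyperbolic balls, and the volume measures converge [CC1, CC2]. For continuous $\phi:\mathbb S\to[0,1]$, the functions $u(y)=\int\phi\,d\nu_y$ subconverge by (2.3). Applying (2.4) to $u$ and to $1-u$ shows that the limit has the mean value property. ∎

Let $\delta_L(y)$ be the average of $\delta$ over $B(y,L)\subset\hat Y$. Fubini's theorem and volume doubling give
$$\int_Y\delta_L\le C(L)\,\mathcal E.\tag{3.4}$$

**Lemma 3.5.** *Suppose that $\delta_L(y_0)\to0$ for all $L$, and move $F(y_0)$ to a fixed point. Then $\mathrm{vol}\,B(y_0,L)\to V(L)$ for all $L$, the maps $F$ subconverge to an isometry $F_\infty$ of $\mathbf H$, and the limit family is $(\mathrm{vis}_{F_\infty(y)})$.*

*Proof.* By (3.3), the function $\min(|\mathring H|,\frac15)$ is uniformly Lipschitz. Lemma 3.2 and volume doubling show that it tends to $0$ uniformly on balls of fixed radius. On such balls $F$ is uniformly Lipschitz and $\|\mathrm{cof}(dF)\|\le1+C\sqrt\delta$.

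Given $L$, choose $L'\in[L,L+1]$ so that $B=B(y_0,L')$ satisfies $\int_{\partial B}\sqrt\delta=o(\mathrm{vol}\,B)$. Put $w=\mathrm{vol}\,F(B)$. Lemma 2.2 and the Bishop–Gromov inequality give
$$I(w)/w\le V'(L')/V(L')+o(1).$$
Hence $\mathrm{vol}\,B\ge w\ge V(L')-o(1)$, and Lemma 3.4 applies.

The limit map $F_\infty$ satisfies (3.1) with $\mathring H=0$. It is therefore smooth, and Lemma 3.2 applies to it. Our lower bound on $w$ passes to the limit, so $|\mathrm{Jac}\,F_\infty|\equiv1$. For a suitable orientation we get $S=0$ and $p=b$. Thus $F_\infty$ is an isometry, which we may take to be the identity. Then $\nu_y=e^{-N(B_\xi(y)-B_\xi(o))}\nu_o$ for any origin $o$. All these measures have mass one, so $\nu_o=\mathrm{vis}_o$ by uniqueness in the Poisson representation. ∎

We now fix a small $\eta=\eta(n,\alpha)>0$ with $(1+\eta)\vartheta<1$. The further smallness conditions on $\eta$ below depend only on $n$.

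**Definition 3.6.** Put $R(y)=\max(20,\vartheta\,t(F(y)))$. A point $y\in\hat Y$ is *good* if:

- (a) $|\mathring H|\le\frac1{10}$ on $B(y,1)$;
- (b) $F$ changes distances between points of $B(y,20)$ by at most $\eta$, and every point of $B(F(y),19)$ is within $\eta$ of $F(B(y,20))$;
- (c) $\mathrm{vol}\,B(y,R(y))\ge(1-\eta)V(R(y))$.

**Lemma 3.7.** *Fix $t_0$. If $\varepsilon$ is small enough, then there is a good point $y$ with $t(F(y))\le1$. Moreover, whenever $y$ is good and $t(F(y))\le t_0$, all points of $B(y,10)$ are good. For $n=3$ no bound on $t(F(y))$ is needed.*

*Proof.* Let $\varepsilon\to0$. The set $\{t\le1\}\subset X$ has volume at least $c(n)$. So does its preimage in $Y$, because $F$ is onto and $|\mathrm{Jac}\,F|\le1$. By (3.4), this preimage contains points to which Lemma 3.5 applies. They are eventually good.

Now let $y$ be good. By (b) and volume doubling, at most $C(L)\,m_{11}(F(y))$ elements of $\Gamma$ move $y$ by $2L$ or less. This bounds the multiplicity of $B(y,L)\to Y$. By (c) and (2.2),
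$$\delta_L(y)\le C(L)\,\varepsilon\,e^{j(1-\alpha)t(F(y))}\to0.$$
We conclude by Lemma 3.5, since the radii in (c) stay bounded. ∎

## 4. A limit measure on the sphere at infinity

In this section $n\ge4$. For an integer $k\ge0$, let $A_k\subset\mathbf H$ consist of the thick points and the thin points with $s>k$.

**Definition 4.1.** An *inverse branch* over $A\subset\mathbf H$ is a map $\Psi$ from $A$ to the set of good points such that, for every $x\in A$, we have $d(F\Psi(x),x)\le\eta$, and $d(\Psi(x),\Psi(x'))\le1$ for all $x'\in A$ close enough to $x$.

Suppose that $x$ and $x'$ are joined by a path in $A\cap B(x,10)$. Then
$$d(\Psi(x),\Psi(x'))\le d(x,x')+3\eta.\tag{4.1}$$
Indeed, by (b), along the path this distance either satisfies (4.1) or is at least $20$, and it cannot jump by more than $1$.

**Proposition 4.2.** *If $\varepsilon=\varepsilon(n,\alpha)$ is small enough, the following holds. For every $k$, every inverse branch $\Psi$ over $A_k$ and every $x\in A_k$, all points of $B(\Psi(x),10)$ are good.*

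The proof occupies this section and the beginning of the next. Take a sequence of counterexamples with $\varepsilon\to0$. By Lemma 3.7, $t:=t(x)\to\infty$. Move $x$ to a fixed origin $o$, with polar coordinates $(r,\theta)$, and put $d\theta=\mathrm{vis}_o$.

From now on $s$ is the distance to the axis of the component containing $o$. Functions on $\mathbf H$ are also regarded as functions on $\hat Y$, by composition with $F$. We put
$$y_0=\Psi(o),\qquad s_0=s(o)>k,\qquad R=\vartheta t,\qquad\lambda=e^{-2R}V(R).$$
We may assume that $\nabla s(o)$ is a fixed vector, and that the endpoints of the axis converge to a set $P\subset\mathbb S$ of one or two points. The letter $K$ denotes a fixed compact subset of $\mathbb S\setminus P$, on which constants may depend.

### The sheet over the outer part of the tube

The set $\mathcal C=\{r\le t-1,\ s\ge s_0\}$ is contained in $A_k$. Let
$$U=\{z\in F^{-1}(\mathcal C):d(z,\Psi F(z))\le1\},\qquad U_K=U\cap\{\theta\in K,\ r\ge R/4\}.$$
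By (b), the distance $d(z,\Psi F(z))$ is either at most $2\eta$ or at least $20$. So $U$ is open and closed in the compact set $F^{-1}(\mathcal C)$. On $U$ we have $|\mathring H|\le\frac1{10}$. The endpoints of a path of length $l$ in $U$ have images at distance at most $(1+\eta)l+\eta$.

The preimages in $U$ of a point $x'\in\mathcal C$ are its preimages in $B(\Psi(x'),5)$. On this ball $F$ has constant degree over $B(x',1)$, and this degree is at most $V(1+2\eta)/V(1)<2$. Hence, for every function $\phi\ge0$ on $\mathbf H$,
$$\int_U\phi\le\int_{\mathbf H}\phi+\int_U\phi\,\delta.\tag{4.2}$$

Seen from $o$, a point $w$ of the axis makes an angle $O(e^{-r(w)})$ with one of the endpoints. So either $r(w)$ is bounded or $\theta(w)$ stays away from $K$. In both cases,
$$d(x',w)\ge r(x')+r(w)-C\qquad\text{whenever }\theta(x')\in K.\tag{4.3}$$
In particular $s\ge s_0+r-C$ over $K$. Applying this last inequality to a compact neighbourhood of $K$, we see that the same alternative, and hence (4.3), holds for all $w$ with $s(w)\le s_0+\ell$, for any fixed $\ell$.

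**Lemma 4.3.** *For every fixed $L$, we have $R\int_{U_K}(\delta+\delta_L+|\tau|)=o(\lambda)$.*

*Proof.* Suppose that $z$ and $\gamma z$ belong to $U_K$. Their images lie in the same thin component, so $\gamma$ preserves the axis. By (4.3), $o$ is within bounded distance of the perpendicular from $F(z)$ to the axis. It is therefore within bounded distance of the point $x'$ of this perpendicular where $s=s_0$. For the same reason it is within bounded distance of $\gamma x'$. Thus $d(o,\gamma o)\le C$.

The map $U_K\to Y$ therefore has multiplicity at most $m_C(o)$. By (2.2), (3.4) and Lemma 3.3, the integral is $O(e^{j(1-\alpha)t})$. Now use (2.1). ∎

### A modified distance function

Nothing is known yet about $\hat Y$ over the inner parts of the tubes. Minimizing geodesics might take shortcuts there and enter $U$ from the outside. We discard such geodesics as follows.

Let $y$ be any sequence of points such that $d(y,y_0)$ and $r(y)$ are bounded, and fix $\ell>6+\sup r(y)$. A path from $y$ is *admissible* if it has a terminal segment which lies in $U$ and meets $\{s\le s_0+\ell\}$. For $z\in U$, let $\rho(z)\in[0,\infty]$ be the infimum of the lengths of admissible paths ending at $z$.

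Where $\rho$ is finite, this infimum is attained, and $\rho$ is locally $1$-Lipschitz in the interior of $U$. Since $\rho\ge d(y,\cdot)$,
$$\mathrm{vol}\{\rho\le u\}\le V(u).\tag{4.4}$$
By (4.3), we eventually have $\rho\ge R/5$ on $U_K$.

**Lemma 4.4.** *Fix $c$. Eventually, on $U_K\cap\{\rho\le R+c\}$ we have $r\le t-3$, $|\nabla\rho|=1$ almost everywhere, and $\Delta\rho\le N\coth\rho$ in the sense of distributions.*

*Proof.* Take a shortest admissible path to such a point $z$, and consider its maximal terminal segment in $U$. This segment contains a point $w$ with $s(w)\le s_0+\ell$. Let $z'$ be any point of the segment, and write $\bar d$ for the distance between images under $F$.

If $z'$ precedes $w$, then (4.3) gives $r(z')\le\bar d(z',w)+\bar d(w,z)+C$. Otherwise it gives
$$2r(z')\le r(w)+r(z)+\bar d(w,z')+\bar d(z',z)\le2\bar d(w,z')+2\bar d(z',z)+C.$$
In both cases $r(z')\le(1+\eta)R+C\le t-3$.

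The segment therefore starts at $y$ or on $\{s=s_0\}$. Consequently the path has a terminal segment which lies in the interior of $U$ and starts in $\{s<s_0+\ell\}$. All nearby paths from $y$ are then admissible, so our path is a geodesic. The usual variations, with fields $(\sinh u/\sinh\rho(z))E(u)$ and $E$ parallel, give a smooth upper support function for $\rho$ at $z$. Its gradient at $z$ is a unit vector, and its Laplacian there is at most $N\coth\rho(z)$. The assertions follow. ∎

**Lemma 4.5.** *For some $K$, we have $\liminf\mathrm{vol}(U_K\cap\{\rho\le R\})/V(R)>0$.*

*Proof.* Let $K$ be the cap of radius $\pi/4$ about $\nabla s(o)$. Convexity gives $s\ge s_0+r/\sqrt2$ over $K$, and shows that $P$ makes an angle at least $\pi/2$ with $\nabla s(o)$.

Choose $z_1\in B(y_0,6)$ with $F(z_1)$ within $\eta$ of $\exp_o(5\nabla s)$. By (c) and the Bishop–Gromov inequality, the directions of minimizing geodesics from $y_0$ to $B(z_1,\frac1{10})$ fill a proportion at least $c(n)$ of the unit sphere. We require $\eta<c(n)/2$. For $u\le R-1$, minimizing geodesics with these directions then sweep out a volume at least $(c(n)-\eta)V(u)$ in $B(y_0,u)$.

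Let $\gamma$ be such a geodesic. By (4.1) and (b), $\gamma(5)\in U$. As long as $\gamma([5,u])\subset U$, the curve $F\circ\gamma$ is isometric up to $\eta$ on each subinterval of $[0,u]$ of length at most $10$. For small $\eta$, the local-to-global property of such curves in $\mathbf H$ gives
$$\theta(\gamma(u))\in K,\qquad u/2\le r(\gamma(u))\le(1+\eta)u+2\eta.$$
Hence $\gamma$ cannot leave $U$ between times $5$ and $R$, and it lies in $U_K$ after time $R/2$. Preceded by a segment from $y$ to $y_0$, it is admissible. Taking $u=R-1-d(y,y_0)$ proves the lemma. ∎

### The inequality at infinity

Consider the images of the measures $dv_g/V(R)$ on $U\cap\{r\ge R/4,\ \rho<\infty\}$ under the map $(\rho-R,\theta)$. By (4.4), they subconverge to a measure $\Lambda$ on $\mathbf R\times(\mathbb S\setminus P)$. Again by (4.4), their mass in $\{u<-c\}$ is $O(e^{-Nc})$, where $u$ is the first coordinate.

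**Proposition 4.6.** *We have $\Lambda=Ne^{Nu}du\otimes\kappa$, where $\kappa$ is a measure of mass in $(0,1]$. Extend $\kappa$ by zero to $P$. For every smooth $\chi>0$ and every continuous $h>0$ on $\mathbb S$,*
$$\Big(\int\chi^Nd\kappa\Big)^{1-\frac2N}\le\int\chi^{N-2}d\kappa+\frac{N-2}N\int\chi^{N-4}|d\chi|^2\,d\kappa_h,\tag{4.5}$$
*where $d\kappa_h=\frac{N-2}Nh^{-2}d\kappa+\frac2Nh^{N-2}d\theta$.*

*Proof.* We first take $\chi=\chi_1^4$, where $\chi_1\ge0$ is smooth and supported in some $K$. Put
$$\tilde\rho=\rho-\log\chi,\qquad v=\nabla\tilde\rho,\qquad\Omega=U_K\cap\{\tilde\rho<R\},\qquad\varphi=\beta(r)\,(R-\tilde\rho)_+,$$
where the cut-off $\beta$ rises linearly from $0$ at $R/4$ to $1$ at $R/4+1$.

On $\Omega$ we have $\chi\ge e^{-R}$, so $|\nabla\log\chi|\le Ce^{-r}\chi^{-1/4}\le C$. Thus $v$ is bounded. By Lemma 4.4, $\varphi$ is Lipschitz with compact support in the interior of $U$, and $\varphi\le R+C$.

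Since $N/4<N-2$, (4.2) shows that $\Omega\cap\{\beta<1\}$ has volume $o(\lambda/R)$. All terms caused by $\beta$ are therefore $o(\lambda)$. We use this fact and Lemma 4.3 without further comment. With the identification of Lemma 3.2, put
$$Q=\int_\Omega|\nabla\log\chi|^2,\qquad D=\int_\Omega|v-\partial_r|^2,\qquad G=\int_\Omega\langle S\partial_r,\partial_r\rangle.$$
Note that $\int_\Omega\sqrt\delta\,|v-\partial_r|=o(\sqrt{\lambda D})$.

*Step 1: the cost of $\chi$.* Put $r_*=R+\log(\chi h)$ and use
$$e^{-2r}\le e^{-2r_*}+(e^{-2r}-e^{-2r_*})_+.$$
We integrate the first term over $\Omega$. We bound the second by (4.2), applied on $\{r\ge R/4,\ \chi\ge e^{-R}\}$. Since $\|dF\|\le1+C\sqrt\delta$, this gives
$$\frac Q\lambda\le\frac{4+o(1)}{V(R)}\int_\Omega\frac{|d\chi|^2}{\chi^4h^2}+\frac8{N-2}\int\chi^{N-4}|d\chi|^2h^{N-2}d\theta+o(1),\tag{4.6}$$
where $|d\chi|$ is the spherical norm. The first integrand is $O(\chi^{-5/2})$. By (4.4), the set $\Omega\cap\{\chi\le2^{-l}\}$ has volume $O(2^{-lN}V(R))$. As $N\ge3$, this integrand is uniformly integrable, and $Q=O(\lambda)$.

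In the same way $\int_\Omega e^{-2r}=O(\lambda)$. From (4.4) we also get $\int\varphi\,(\coth\rho-1)=O(\lambda)$.

*Step 2: $D=O(\lambda)$ and $G=o(\lambda)$.* Let $Z=\mathrm{cof}(dF)^*\partial_r$. This field is dual to the pull-back of the $(n-1)$-form $\iota_{\partial_r}dv_{g_0}$. Since $\mathrm{cof}(dF)=\mathrm{Id}-S^*+O(\delta)$, we have
$$\mathrm{div}\,Z=N(1-\delta)\coth r,\qquad dF(Z)=(1-\delta)\partial_r,\qquad Z=\partial_r-S\partial_r+O(\delta).$$
Testing $\Delta\rho$ and $\mathrm{div}\,Z$ against $\varphi$ gives
$$\int_\Omega\langle v,\nabla\rho\rangle\le N\int\varphi\coth\rho+o(\lambda),\qquad\int_\Omega\langle v,Z\rangle\ge N\int\varphi-o(\lambda).\tag{4.7}$$
Subtract these inequalities and use $2\langle v,\nabla\rho-\partial_r\rangle=|v-\partial_r|^2-|v-\nabla\rho|^2$. We obtain
$$D\le O(\lambda)+2|G|+o(\sqrt{\lambda D}).\tag{4.8}$$

Next, $\Delta r=\coth r\,(|dF|^2-|\nabla r|^2)+\langle\tau,\partial_r\rangle$ and $|dF|^2=n+O(\delta)$. Therefore
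$$\nabla r-Z=(S+S^*)\partial_r+O(\delta),\qquad\mathrm{div}(\nabla r-Z)=-2\coth r\,\langle S\partial_r,\partial_r\rangle+O(\delta+|\tau|).$$
Test this against $\beta\,(1-e^{\tilde\rho-R})_+$. We may replace $\coth r$ by $1$, because $\int_\Omega e^{-2r}\sqrt\delta=o(\lambda)$. The result is
$$-2\int_\Omega(1-e^{\tilde\rho-R})\langle S\partial_r,\partial_r\rangle=2\int_\Omega e^{\tilde\rho-R}\langle S\partial_r,\partial_r\rangle+o(\lambda+\sqrt{\lambda D}).$$
Thus $G=o(\lambda+\sqrt{\lambda D})$. Together with (4.8), this proves the claim.

*Step 3: the form of $\Lambda$.* Let $\phi(u,\theta)$ be smooth with compact support. Apply Step 2 with $\chi$ equal to a large constant near the directions of this support. It shows that $\langle\nabla\rho,Z\rangle\to1$ there in $L^1(dv_g/V(R))$.

Now integrate $\mathrm{div}(\beta\,\phi(\rho-R,\theta)Z)$. No derivative in $\theta$ appears, since $dF(Z)$ is radial. We get $\int(\partial_u\phi+N\phi)\,d\Lambda=0$, which gives the stated form of $\Lambda$. The mass of $\kappa$ is at most $1$ by (4.4), and it is positive by Lemma 4.5.

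*Step 4: the isoperimetric comparison.* Pointwise,
$$|\mathrm{cof}(dF)v|\le\tfrac12\big(1+|\mathrm{cof}(dF)v|^2\big)=\langle v,\nabla\rho\rangle+\tfrac12|\nabla\log\chi|^2-\langle Sv,v\rangle+O(\delta).$$
By Step 2, $\int_\Omega\langle Sv,v\rangle=o(\lambda)$. So (4.7) gives
$$\int|\mathrm{cof}(dF)\nabla\varphi|\le N\int\varphi\coth\rho+\tfrac12Q+o(\lambda).$$

For a lower bound, apply Lemma 2.2 to $\{\varphi>c\}$ with $w=w_c:=\mathrm{vol}\{\varphi>c\}$. Its right-hand side is at least $I(w_c)-C(1+\int_\Omega\delta)$. Integrate over $0\le c\le R+C$ using the coarea formula. The terms $N\int\varphi$ cancel, and we are left with
$$\int_0^\infty I_0(w_c)\,dc\le N\int\varphi\,(\coth\rho-1)+\tfrac12Q+o(\lambda).$$

By Step 3, $w_c/V(R)\to e^{-Nc}\int\chi^Nd\kappa$. Using (2.5), Fatou's lemma and (4.6), we find
$$\liminf\frac1\lambda\int_0^\infty I_0(w_c)\,dc\ge\frac{2N^2}{(N-2)^2}\Big(\int\chi^Nd\kappa\Big)^{1-\frac2N},$$
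$$\lim\frac N\lambda\int\varphi\,(\coth\rho-1)=\frac{2N^2}{(N-2)^2}\int\chi^{N-2}d\kappa,$$
$$\limsup\frac Q{2\lambda}\le\frac{2N}{N-2}\int\chi^{N-4}|d\chi|^2d\kappa_h.$$
This proves (4.5) for our compactly supported $\chi$.

*Step 5: removing $P$.* Let $\chi>0$ be smooth. Points have zero $N$-capacity in $\mathbb S$. So there are smooth cut-offs $\psi$, vanishing near $P$ and equal to $1$ outside neighbourhoods shrinking to $P$, with $\int|d\psi|^Nd\theta\to0$.

Apply the inequality to $\chi\psi^4$ and $h+|d\psi|$. On the shrinking neighbourhoods, the gradient term is bounded by $C\,d\kappa+C(1+|d\psi|^N)\,d\theta$. Its integral there tends to $0$, and (4.5) follows. ∎

## 5. The limit map is an isometry

**Lemma 5.1.** *Let $y$ be a sequence with $d(y,y_0)$ bounded. After extraction, $F(y)$ converges to a point $x_\infty$, the measures $\nu_y$ converge to $\mathrm{vis}_{x_\infty}$, and $\mathrm{vol}\,B(y,R+c)/V(R+c)\to1$ for every fixed $c$.*

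*Proof.* Suppose first that $F(y)$ is bounded, so that Section 4 applies. Taking $\chi=1$ in (4.5) shows that $\kappa$ has mass $1$. This gives the assertion about volumes.

Fix $K$. By Lemma 4.3, we can discard a set of volume $o(V(R))$ from $U_K$ so that Lemma 3.5 applies to every sequence of remaining points $z$. Seen from $F(z)$, the measure $\nu_z$ is then asymptotically visual. Since $r(z)\to\infty$, it concentrates at $\theta(z)$.

Let $\phi\ge0$ be continuous and supported in $K$. Applying (2.4) to $z\mapsto\int\phi\,d\nu_z$ gives
$$\liminf\int\phi\,d\nu_y\ge\int\phi\,d\kappa.$$
As $K$ is arbitrary and $\kappa$ has mass $1$, we conclude that $\nu_y\to\kappa$.

By (3.1), the components $b_1,\dots,b_n$ of $b(x_\infty,\cdot)$ have mean zero for $\kappa$. Put $\chi=1+\omega b_i$ in (4.5) and expand to second order in $\omega$. This gives
$$N\int b_i^2\,d\kappa\le\int|db_i|^2\,d\kappa_h.$$
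The map $b(x_\infty,\cdot)$ is conformal. If $h_0$ is its conformal factor, then $\sum|db_i|^2=Nh_0^2$ and $\mathrm{vis}_{x_\infty}=h_0^Nd\theta$. Take $h=h_0e^\phi$, with $\phi$ any continuous function, and sum over $i$:
$$1\le\frac{N-2}N\int e^{-2\phi}\,d\kappa+\frac2N\int e^{(N-2)\phi}\,d\mathrm{vis}_{x_\infty}.$$
Equality holds at $\phi=0$, so the first variation vanishes there. This says that $\kappa=\mathrm{vis}_{x_\infty}$.

In particular the lemma holds for $y=y_0$. For general $y$, (2.3) gives $\nu_y\le C\nu_{y_0}$. The limits of $\nu_y$ thus have no atoms, so $F(y)$ is bounded and the first case applies. ∎

*Proof of Proposition 4.2.* By Lemmas 5.1 and 3.4, $(\hat Y,y_0)$ converges to $\mathbf H$. The maps $F$ converge locally uniformly to the barycenter map $F_\infty$ of the limit family. This map is smooth, and the limit family is $(\mathrm{vis}_{F_\infty(y)})$.

Hence $e^{-NB_\xi\circ F_\infty}$ is harmonic for every $\xi$. This means that
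$$\langle\tau(F_\infty),b\rangle+|dF_\infty|^2=n\,|dF_\infty^*b|^2$$
for every unit vector $b$. Separating the odd and even parts in $b$, we see that $F_\infty$ is harmonic and that $F_\infty^*g_0=a\,g_0$ for some function $a\ge0$.

For a harmonic map, $\mathrm{div}(F_\infty^*g_0)=\frac12d|dF_\infty|^2$. Thus $da=\frac n2da$, and $a$ is constant. It is non-zero by (b) at $y_0$, and comparing curvatures gives $a=1$. So $F_\infty$ is an isometry.

Conditions (a) and (b) therefore hold eventually at all points $y\in B(y_0,10)$. Since $R(y)\le R+11$, Lemma 5.1 and the Bishop–Gromov inequality give (c). This contradicts the choice of the sequence. ∎

**Proposition 5.2.** *For $n\ge3$ and $\varepsilon=\varepsilon(n,\alpha)$ small enough, every point of $\hat Y$ is good.*

*Proof.* For $n=3$ this follows from Lemma 3.7 and connectedness. Let $n\ge4$.

We first construct a branch over the thick part. Consider pairs $(x,y)$ with $x$ thick, $y$ good and $d(F(y),x)\le\eta$. Identify $(x,y)$ with $(x,y')$ when $d(y,y')\le1$; by (b), this is an equivalence relation. By Lemma 3.7 such pairs exist, and each pair determines, over every thick point of $B(x,1)$, a unique class represented in $B(y,2)$. The classes thus form a covering of the thick part, which is simply connected. A section gives an inverse branch. For large $k$, the set $A_k$ is exactly the thick part.

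Next we extend a branch $\Psi$ from $A_k$ to $A_{k-1}$, for $k\ge1$. For $x\in A_{k-1}$ within distance $\frac12$ of a thin component, let $x^+\in A_k$ be obtained by moving $x$ a distance $1$ directly away from the axis of that component. If $x\notin A_k$, use (b) to choose $\Psi(x)\in B(\Psi(x^+),2)$ with $d(F\Psi(x),x)\le\eta$. This point is good by Proposition 4.2. If $x\in A_k$, then $[x,x^+]\subset A_k$, so $d(\Psi(x),\Psi(x^+))\le2$ by (4.1).

Thus, for $x$ in the closure of a thin component and $x'$ close to $x$, we have $d(\Psi(x),\Psi(x'))\le5$. Condition (b) improves this bound to $1$. The extension is therefore an inverse branch.

By induction we obtain a branch over $A_0$, the complement of the axes. Suppose that $d(y,\Psi(x))\le2$. Choose $x'$ within $\eta$ of $F(y)$ so that $[x,x']\subset A_0$. By (4.1) and (b), $d(y,\Psi(x'))\le3\eta$. Since $\hat Y$ is connected, it follows that every point lies within $3\eta$ of $\Psi(A_0)$. By Proposition 4.2, every point is good. ∎

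*End of the proof of Theorems 1.2 and 1.3.* All unit balls of $\hat Y$ are now Gromov–Hausdorff close to hyperbolic balls. We use Perelman's pseudolocality theorem, the isoperimetric inequality of Cavalletti and Mondino, and a distance distortion estimate, as stated in [HKRX, Theorems 1.6 and 1.8, Lemma 1.11, Remark 1.13].

Applied on $\hat Y$, these results give the following. For every $\omega>0$ there is $t_1\in(0,\omega)$ such that, if $\eta$ is small enough in terms of $n$ and $\omega$, the Ricci flow of $g$ exists up to time $t_1$. Moreover, the lift $g'$ of $t_1^{-1}g(t_1)$ to $\hat Y$ satisfies:

- $|\mathrm{Rm}_{g'}|\le\omega$, and unit balls have volume at least $c(n)$;
- $|d_{g'}-t_1^{-1/2}d_g|\le\omega$ whenever one of these two distances is at most $1$.

The metric $g'$ therefore has injectivity radius at least some $i_0(n)\in(0,1)$. Shi's estimates bound the derivatives of its curvature. If also $\eta\le\omega\sqrt{t_1}$, then $F:(\hat Y,g')\to(\mathbf H,t_1^{-1}g_0)$ changes distances up to $1$ by at most $2\omega$.

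Fix a smooth function $\phi\ge0$, supported in $[0,i_0/4]$ and equal to $1$ near $0$. Let $\Phi(y)$ be the Riemannian center of mass of the measure $F_*\big(\phi(d_{g'}(y,\cdot))\,dv_{g'}\big)$. The map $\Phi$ is smooth and equivariant.

Let $\omega\to0$, with arbitrary base points. On balls of radius $i_0/2$, both metrics converge smoothly to the Euclidean metric, and $F$ subconverges uniformly to an affine isometry. Differentiating the equation for the center of mass involves no derivative of $F$. Hence $\Phi$ converges in $C^1$ to the same isometry near the base point.

For some $\omega=\omega(n)$, the map $\Phi$ is therefore a local diffeomorphism everywhere. This fixes the last condition on $\eta$, after which $\varepsilon$ is given by Proposition 5.2. Since $Y$ is closed and $X$ is aspherical, $\Phi$ descends to a smooth covering $Y\to X$ homotopic to $f$. ∎

## References

- [Be] L. Bessières, *Un théorème de rigidité différentielle*, Comment. Math. Helv. 73 (1998).
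- [BBCG] L. Bessières, G. Besson, G. Courtois, S. Gallot, *Differentiable rigidity under Ricci curvature lower bound*, Duke Math. J. 161 (2012); arXiv:0805.3845.
- [BCG] G. Besson, G. Courtois, S. Gallot, *Entropies et rigidités des espaces localement symétriques de courbure strictement négative*, Geom. Funct. Anal. 5 (1995).
- [CC1] J. Cheeger, T. Colding, *Lower bounds on Ricci curvature and the almost rigidity of warped products*, Ann. of Math. 144 (1996).
- [CC2] J. Cheeger, T. Colding, *On the structure of spaces with Ricci curvature bounded below I*, J. Differential Geom. 46 (1997).
- [CRX] L. Chen, X. Rong, S. Xu, *Quantitative volume space form rigidity under lower Ricci curvature bound*, arXiv:1604.06986.
- [Co] C. Connell, *Smooth volume rigidity for manifolds with negatively curved targets*, arXiv:0710.1104.
- [CDNPSW] C. Connell, X. Dai, J. Núñez-Zimbrón, R. Perales, P. Suárez-Serrato, G. Wei, *Volume entropy and rigidity for RCD-spaces*, arXiv:2411.04327.
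- [DJ] S. Dutta, M. Javaheri, *Rigidity of conformally compact manifolds with the round sphere as the conformal infinity*, Adv. Math. 224 (2010).
- [FJ] F. T. Farrell, L. E. Jones, *Negatively curved manifolds with exotic smooth structures*, J. Amer. Math. Soc. 2 (1989).
- [He] J. Hersch, *Quatre propriétés isopérimétriques de membranes sphériques homogènes*, C. R. Acad. Sci. Paris 270 (1970).
- [HKRX] H. Huang, L. Kong, X. Rong, S. Xu, *Collapsed manifolds with Ricci bounded covering geometry*, arXiv:1808.03774.
- [Ja] F. Jäckel, *Effective stability of negatively curved Einstein metrics in dimensions at least 4*, arXiv:2502.16692.
- [LQS] G. Li, J. Qing, Y. Shi, *Gap phenomena and curvature estimates for conformally compact Einstein manifolds*, arXiv:1410.6402.
- [LW] P. Li, J. Wang, *Complete manifolds with positive spectrum II*, J. Differential Geom. 62 (2002).
- [Mi] J. Millson, *On the first Betti number of a constant negatively curved manifold*, Ann. of Math. 104 (1976).
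- [NZ] W. Neumann, D. Zagier, *Volumes of hyperbolic three-manifolds*, Topology 24 (1985).
- [Re] A. Reznikov, *The volume and the injectivity radius of a hyperbolic manifold*, Topology 34 (1995).
- [ST] Y. Shi, G. Tian, *Rigidity of asymptotically hyperbolic manifolds*, arXiv:math/0402358.
- [So] A. Song, *Entropy and stability of hyperbolic manifolds*, arXiv:2302.07422.
- [Wa] X. Wang, *Harmonic functions, entropy, and a characterization of the hyperbolic space*, arXiv:0711.4592.
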